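\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Lip}{Lip}
\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1.}}

\title{Anomalous critical slowing down of long-range Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Glauber dynamics for the long-range Ising model has an anomalous dynamic exponent below the upper critical dimension. Suppose that the couplings on $\Z^d$ are comparable to $|x-y|^{-d-\alpha}$, where $d/2<\alpha<\min(2,d)$. This includes Dyson's chain for every $\alpha\in(1/2,1)$. Then for some $c,\eps>0$, the relaxation time and the susceptibility $\chi$ in a box of side $L$ satisfy
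\[
   \trel\geq c\,\chi^{1+\eps}\quad\text{for all }\beta\leq\beta_c,
   \qquad\qquad
   \trel\geq c\,L^{\alpha+\eps}\quad\text{at }\beta=\beta_c .
\]
Thus the classical inequality $\trel\geq\chi$ misses by a power, as renormalization group calculations have predicted since the 1970s. The proof requires neither a small parameter nor reflection positivity.

The main tool is a general criterion for ferromagnets, under which the ratio $\trel/\chi$ grows exponentially in the number of scales at which block spins are non-Gaussian.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Fix $\alpha>0$ and a symmetric function $J:\Z^d\setminus\{0\}\to(0,\infty)$ with $J(x)\asymp|x|^{-d-\alpha}$. The {\em long-range Ising model} on a finite set $S\subseteq\Z^d$, at inverse temperature $\beta$ and with free boundary conditions, is the probability measure on $\{-1,1\}^S$ given by
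\[
   \mu_S(\sigma)\propto\exp\Big(\sum_{\{x,y\}\subseteq S}J_{xy}\,\sigma_x\sigma_y\Big),\qquad J_{xy}:=\beta J(x-y).
\]
Write $\av{\cdot}_S$ for its expectation and $M_S:=\sum_{x\in S}\sigma_x$ for the magnetization. The {\em susceptibility} of the box $\Lambda_L:=\{0,\ldots,L-1\}^d$ is
\[
   \chi(L):=L^{-d}\av{M_{\Lambda_L}^2}_{\Lambda_L}.
\]
Suppose that $d\geq2$, or that $d=1$ and $\alpha<1$ \cite{Dys69}. Then there is a {\em critical} value $\beta_c\in(0,\infty)$ such that $\chi(\infty):=\lim_{L}\chi(L)$ is finite exactly when $\beta<\beta_c$. It is also the threshold for spontaneous magnetization \cite{ABF87}.

In the (heat-bath) {\em Glauber dynamics}, each spin is resampled at rate one from its conditional law given the others. Let $\trel(L)$ denote the inverse spectral gap of this chain on $\Lambda_L$. At $\beta_c$ one expects that $\trel(L)=L^{z+o(1)}$, where $z$ is called the {\em dynamic critical exponent}.

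\paragraph{The conventional theory}
Using the magnetization as a test function gives
\begin{equation}\label{eq:classical}
   \trel(L)\geq\chi(L),
\end{equation}
an inequality that goes back to Abe and Hatano \cite{AH69} and Halperin \cite{Hal73}. The conventional, or van Hove, theory of critical slowing down asserts that the two sides have the same exponent. For long-range models, one expects $\chi(L)\asymp L^\alpha$ at $\beta_c$ \cite{FMN72}, until $\alpha$ reaches a threshold beyond which the short-range exponents take over \cite{Sak73}. So the conventional value is $z=\alpha$.

The renormalization group calculations initiated by Halperin, Hohenberg, and Ma \cite{HHM72} predict that this value is correct when $d>2\alpha$, but that $z>\alpha$ below the upper critical dimension, that is, when $d<2\alpha$. The effect is a delicate one, as it first appears at second order in $2\alpha-d$. We refer to \cite{PID26} for recent computations and a comparison with simulations.

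We know of no earlier lower bound for these models that improves on \eqref{eq:classical} by a power. Upper bounds in terms of the susceptibility are given in \cite{BD24}. For the statics, the rigorous renormalization group reaches below the upper critical dimension for weakly coupled $|\varphi|^4$ models with $2\alpha-d$ small \cite{Sla18}.

More is known for nearest-neighbor interactions. In the plane, Lubetzky and Sly \cite{LS12} proved a polynomial upper bound along with the conventional lower bound $z\geq7/4$. Masaoka, Soejima, and Watanabe \cite{MSW25} then showed that $z\geq2$ in every dimension $d\geq 2$. Their argument uses the finite range of the interaction, and it yields the exponent of the Gaussian model. For long-range interactions the Gaussian exponent is $\alpha$, so to go beyond it one has to use that the critical model is not Gaussian.

\paragraph{Flows and weights}
Write $M=M_{\Lambda_L}$, and let $\nabla_x$ denote the discrete derivative in the spin $\sigma_x$. Solving the Poisson equation for $M$ produces nonnegative functions $u_x$ such that
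\begin{equation}\label{eq:ibp-intro}
   \av{FM}=\sum_x\av{u_x\nabla_xF}\quad\text{for all $F$},\qquad\text{and}\qquad \sum_x\av{u_x^2}\leq\trel\av{M^2}.
\end{equation}
One can regard $u$ as an electrical flow on the hypercube, running from negative to positive magnetization. For a Gaussian field, the identity in \eqref{eq:ibp-intro} is integration by parts and each $u_x$ is constant. In general, \eqref{eq:classical} is what one obtains from $\av{u_x^2}\geq\av{u_x}^2$. To improve it, we show that $u_x$ puts much of its mass on an atypical set of configurations.

Take $F$ to be the cube of the magnetization of a block. If the relevant fourth cumulant is not small, then \eqref{eq:ibp-intro} forces the flow to favor configurations in which this magnetization is smaller than usual. Such a bias is cheap at one scale, but exponentially unlikely at many scales simultaneously.

We turn this into a bound by testing the flow against a weight with small second moment, as in the method of extremal length \cite{Duf62}. Multiscale weights normalized in $L^2$ have been used to bound the speed of random walks by Lee \cite{Lee21} and by Ganguly and Lee \cite{GL22}. Here the weight lives on the space of spin configurations, and it is a product of one factor per scale.

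\paragraph{The rate of relaxation}
The following theorem confirms the prediction.

\begin{theorem}\label{thm:main}
Suppose that $d/2<\alpha<\min(2,d)$, and that $J$ is symmetric with $J(x)\asymp|x|^{-d-\alpha}$. Then there are $c,\eps>0$ such that for every $L\geq1$:
\begin{enumerate}
\item[\textup{(i)}] For all $\beta\leq\beta_c$, it holds that $\trel(L)\geq c\,\chi(L)^{1+\eps}$.
\item[\textup{(ii)}] At $\beta=\beta_c$, it holds that $\trel(L)\geq c\,L^{\alpha+\eps}$.
\end{enumerate}
\end{theorem}

The admissible values of $\alpha$ are $(1/2,1)$ for $d=1$, $(1,2)$ for $d=2$, and $(3/2,2)$ for $d=3$. Part (ii) says that $z>\alpha$, without assuming that the exponent exists. Letting $L\to\infty$ in part (i) gives
\[
   \liminf_{L\to\infty}\trel(L)\geq c\,\chi(\infty)^{1+\eps},\qquad\beta<\beta_c .
\]
So if the left side and $\chi(\infty)$ diverge with exponents $\Delta$ and $\gamma$ as $\beta\uparrow\beta_c$, then $\Delta>\gamma$. The threshold $\alpha=d/2$ is the predicted one. Our $\eps$ is very small and we do not attempt to identify $z$. We also do not treat the inverse-square chain $d=\alpha=1$.

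The criterion behind Theorem~\ref{thm:main} is Theorem~\ref{thm:criterion}, which concerns arbitrary finite ferromagnets. To apply it, we show that a small fourth cumulant must grow from one scale to the next whenever the long-range couplings have an effect of order one at that scale. At the remaining scales, a separate argument shows that the dynamics slows down faster than the exponent $\alpha$ allows. Because of this dichotomy, we never need to decide on which side of the short-range threshold $\alpha$ lies.

\subsection{Preliminaries}

We write $|x|$ for the $\ell^\infty$ norm. The notation $a\lesssim b$ means that $a\leq Cb$, where $C$ depends only on $d$, $\alpha$, and $J$, and $a\asymp b$ means that $a\lesssim b\lesssim a$. The same dependence is allowed for constants named $c$ and $C$.

A {\em ferromagnet} is an Ising measure $\mu$ on a finite set $\Lambda$, with pair couplings $J_{xy}\geq0$ and no external field. We denote its expectation by $\av{\cdot}$, the norm of $L^2(\mu)$ by $\|\cdot\|$, and put $M:=M_\Lambda$. For $B\subseteq\Lambda$, the expectation $\av{\cdot}_B$ retains only the couplings inside $B$.

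Let $E_B$ denote conditional expectation given the spins outside $B$, and let $Q_B:=I-E_B$. Both are orthogonal projections. The Glauber dynamics has generator $-H$, where $H:=\sum_{x}Q_x$, and $1/\trel$ is the smallest nonzero eigenvalue of $H$. Define
\[
   \nabla_xf:=\tfrac12\big(f|_{\sigma_x=1}-f|_{\sigma_x=-1}\big).
\]
If $c_x\in(0,1]$ denotes the conditional variance of $\sigma_x$ given the other spins, then
\begin{equation}\label{eq:dirichlet}
   \av{F\,Hf}=\sum_{x\in\Lambda}\av{c_x\,\nabla_xF\,\nabla_xf}.
\end{equation}
In particular, $\av{M\,HM}\leq|\Lambda|$, which proves \eqref{eq:classical}.

We write $\kappa$ for joint cumulants. For linear functions of the spins, define
\[
   q(X_1,X_2,X_3,X_4):=-\kappa(X_1,X_2,X_3,X_4),\qquad q(X):=q(X,X,X,X)=3\av{X^2}^2-\av{X^4},
\]
and let $\kappa_6(X)$ be the sixth cumulant of $X$. Odd cumulants of linear functions vanish by symmetry. So if $X_1,\ldots,X_{2n},Y,Y'$ are linear, the product rule for cumulants reads
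\begin{equation}\label{eq:product}
   \kappa(X_1,\ldots,X_{2n},YY')=\kappa(X_1,\ldots,X_{2n},Y,Y')+\sum_{|I|\text{ odd}}\kappa(X_I,Y)\,\kappa(X_{I^c},Y'),
\end{equation}
where $I\subseteq\{1,\ldots,2n\}$ and $X_I$ is the list $(X_i)_{i\in I}$. The left side is the derivative of $\kappa(X_1,\ldots,X_{2n})$ when the measure is tilted by $e^{tYY'}$. Under this tilt, we therefore have
\begin{align}
   \partial_t\av{X_1X_2}&=\av{X_1Y}\av{X_2Y'}+\av{X_1Y'}\av{X_2Y}-q(X_1,X_2,Y,Y'),\label{eq:d2}\\
   \partial_t\,q(X_1,\ldots,X_4)&=\sum_{i=1}^4\Big(\av{X_iY}\,q(X_{\{i\}^c},Y')+\av{X_iY'}\,q(X_{\{i\}^c},Y)\Big)-\kappa(X_1,\ldots,X_4,Y,Y').\label{eq:d4}
\end{align}

\subsection{Correlation inequalities}

Call a linear combination of spins a {\em positive sum} if its coefficients are nonnegative. We use the Griffiths and FKG inequalities freely; see \cite{FV17}. By the former, products of positive sums have nonnegative means and covariances in a ferromagnet, and their means are nondecreasing in the couplings. We need five further results, each valid for every ferromagnet.

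\begin{enumerate}
\item[(C1)] {\bf Gaussian inequality} \cite{New75a}. For positive sums $X_1,\ldots,X_{2n}$,
\[
   \av{X_1\cdots X_{2n}}\leq\sum_{j=2}^{2n}\av{X_1X_j}\Big\langle\prod_{i\neq1,j}X_i\Big\rangle .
\]
The case $n=2$ is the Lebowitz inequality $q(X_1,X_2,X_3,X_4)\geq0$.

\item[(C2)] {\bf Ursell functions.} For positive sums, $\kappa(X_1,\ldots,X_6)\geq0$ \cite{Shl86}, and $q(X_1,\ldots,X_4)$ is nondecreasing in every coupling \cite[Thm.~1]{CJN23}.

\item[(C3)] {\bf Lee--Yang factorization} \cite{New75b}. For a positive sum $X$, one has $\av{e^{tX}}=e^{bt^2}\prod_j(1+t^2/t_j^2)$ with $b\geq0$ and $t_j>0$. Hence $q(X)=12\sum_jt_j^{-4}$ and $\kappa_6(X)=240\sum_jt_j^{-6}$, so that
\[
   \kappa_6(X)\leq6\,q(X)^{3/2}.
\]

\item[(C4)] {\bf Ding--Song--Sun inequality} \cite[Cor.~1.3]{DSS23}. After adding an arbitrary external field, the covariance of $\sigma_x$ and $\sigma_y$ is at most the zero-field correlation $\av{\sigma_x\sigma_y}$.

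\item[(C5)] {\bf Simon--Lieb inequality} \cite{Sim80,Lie80} (see \cite{DT16} for this form). If $o\in S\subseteq\Lambda$ and $z\notin S$, then
\[
   \av{\sigma_o\sigma_z}\leq\sum_{x\in S,\,y\notin S}\av{\sigma_o\sigma_x}_S\,J_{xy}\,\av{\sigma_y\sigma_z}.
\]
\end{enumerate}

For the long-range model, $\av{\cdot}_S$ converges as $S\uparrow\Z^d$ to a translation-invariant state $\av{\cdot}_{\Z^d}$, and $\chi(\infty)=\sum_x\av{\sigma_0\sigma_x}_{\Z^d}$. A standard consequence of the Lebowitz inequality is that $1/\chi(\infty)$ is Lipschitz in $\beta$. In particular, $\chi(\infty)\to\infty$ as $\beta\uparrow\beta_c$.

\section{Slow relaxation of ferromagnets}\label{sec:general}

Throughout this section, $\mu$ is an arbitrary ferromagnet on a finite set $\Lambda$.

\subsection{The non-Gaussian block condition}

Consider partitions $\cP_1,\ldots,\cP_m$ of $\Lambda$, thought of as scales, along with normalizing constants $s_1,\ldots,s_m>0$. Let $B_k(x)$ be the block of $\cP_k$ containing $x$, and define the {\em block spin}
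\[
   Y_{k,x}:=M_{B_k(x)}/s_k .
\]

\begin{assumption}\label{ass:blocks}
There are numbers $A\geq1$ and $\theta\in(0,1]$ for which the following hold.
\begin{enumerate}
\item {\bf Couplings dominate the blocks.} We have $\sum_k1/s_k\leq A$, and for all $y\neq z$,
\[
   \sum_{k\,:\,B_k(y)=B_k(z)}s_k^{-2}\leq A\,J_{yz}.
\]
\item {\bf Distinct scales decorrelate.} For every $x\in\Lambda$ and every $k$,
\[
   \sum_{j=1}^m\av{Y_{j,x}Y_{k,x}}^2\leq A.
\]
\item {\bf Every scale is non-Gaussian.} For every $k$,
\[
   \sum_{B\in\cP_k}q(M_B,M_B,M_B,M)\geq\theta\,s_k^2\,\av{M^2}.
\]
\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:criterion}
Under Assumption~\ref{ass:blocks},
\[
   \trel\geq\exp\Big(\frac{\theta^2m}{36A}-A\Big)\frac{\av{M^2}}{|\Lambda|}.
\]
\end{theorem}

\subsection{Flows and weights on configuration space}

We begin with the flow from \eqref{eq:ibp-intro}. It can also be viewed as a discrete, multivariate form of the zero-bias transformation in Stein's method \cite{GR97}.

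\begin{lemma}\label{lem:flow}
There are functions $u_x\geq0$, for $x\in\Lambda$, such that $\sum_x\av{u_x^2}\leq\trel\av{M^2}$ and
\begin{equation}\label{eq:ibp}
   \av{FM}=\sum_{x\in\Lambda}\av{u_x\nabla_xF}\qquad\text{for every function $F$}.
\end{equation}
In particular, $\av{u_x}=\av{\sigma_xM}$ and $\sum_x\av{u_x}=\av{M^2}$.
\end{lemma}

\begin{proof}
Since $\av{M}=0$, the function $f:=\int_0^\infty e^{-tH}M\,dt$ is well defined and solves $Hf=M$. The heat-bath dynamics of a ferromagnet preserves increasing functions, so $f$ is increasing and $u_x:=c_x\nabla_xf\geq0$. Now \eqref{eq:dirichlet} gives \eqref{eq:ibp}. As $c_x\leq1$, it also gives
\[
   \sum_x\av{u_x^2}\leq\av{f\,Hf}=\av{M\,H^{-1}M}\leq\trel\av{M^2}.\qedhere
\]
\end{proof}

Any weight that is small in $L^2$ but large along the flow now yields a bound on $\trel$.

\begin{corollary}\label{cor:weight}
Let $a,b$ be real numbers. Suppose that the functions $\omega_x>0$ satisfy $\av{\omega_x^2}\leq e^{a}$ for all $x\in\Lambda$, and $\sum_x\av{u_x\log\omega_x}\geq b\av{M^2}$. Then $\trel\geq e^{2b-a}\av{M^2}/|\Lambda|$.
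\end{corollary}

\begin{proof}
The numbers $u_x(\sigma)\mu(\sigma)/\av{M^2}$ form a probability measure on pairs $(x,\sigma)$. The inequalities of Jensen and Cauchy--Schwarz give
\[
   e^{2b}\av{M^2}^2\leq\Big(\sum_x\av{u_x\omega_x}\Big)^2\leq\trel\av{M^2}\cdot|\Lambda|\,e^a.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}

Remove the spin at $x$ from its block spins by setting $X_{k,x}:=Y_{k,x}-\sigma_x/s_k$. This is again a positive sum. Define
\[
   Z_x:=\sum_{k=1}^mX_{k,x}^2,\qquad \omega_x:=\exp\big(\lambda(\av{Z_x}-Z_x)\big),\qquad \lambda:=\frac{\theta}{12A}.
\]

First we bound the second moment of $\omega_x$. Up to an additive constant, $Z_x$ is a combination of the products $\sigma_y\sigma_z$ over pairs $\{y,z\}$, and its coefficients lie in $[0,2AJ_{yz}]$ by Assumption~\ref{ass:blocks}(1). So for $0\leq t\leq1/(2A)$, tilting $\mu$ by $e^{-tZ_x}$ gives a ferromagnet $\av{\cdot}_t$ with smaller couplings. The function $\psi(t):=\log\av{e^{t(\av{Z_x}-Z_x)}}$ has $\psi(0)=\psi'(0)=0$. By the Lebowitz and Griffiths inequalities and Assumption~\ref{ass:blocks}(2),
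\[
   \psi''(t)=\Var_t(Z_x)\leq2\sum_{j,k}\av{X_{j,x}X_{k,x}}_t^2\leq2\sum_{j,k}\av{Y_{j,x}Y_{k,x}}^2\leq2Am.
\]
Since $2\lambda\leq1/(2A)$, we conclude that
\begin{equation}\label{eq:area}
   \av{\omega_x^2}=e^{\psi(2\lambda)}\leq e^{4A\lambda^2m}.
\end{equation}

Next we evaluate the weight along the flow. Fix $k$ and $B\in\cP_k$, and let $Y:=M_B/s_k$. Then $\nabla_x(Y^3)=(3X_{k,x}^2+s_k^{-2})/s_k$ for $x\in B$, and $\nabla_x(Y^3)=0$ otherwise. Applying \eqref{eq:ibp} to $Y$ and to $Y^3$ gives
\[
   q(Y,Y,Y,M)=3\av{Y^2}\av{YM}-\av{Y^3M}\leq\frac{3}{s_k}\sum_{x\in B}\big\langle u_x\big(\av{Y^2}-X_{k,x}^2\big)\big\rangle .
\]
For $x\in B$, Assumption~\ref{ass:blocks}(2) implies that $\av{Y^2}-\av{X_{k,x}^2}\leq2\av{\sigma_xY}/s_k\leq2A/s_k$. Summing over $B\in\cP_k$ and using Assumption~\ref{ass:blocks}(3), we find that
\[
   \sum_{x\in\Lambda}\big\langle u_x\big(\av{X_{k,x}^2}-X_{k,x}^2\big)\big\rangle\geq\Big(\frac{\theta}{3}-\frac{2A}{s_k}\Big)\av{M^2}.
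\]
A further sum over $k$ yields
\begin{equation}\label{eq:length}
   \sum_{x\in\Lambda}\av{u_x\log\omega_x}\geq\lambda\Big(\frac{\theta m}{3}-2A^2\Big)\av{M^2}.
\end{equation}
Finally, insert \eqref{eq:area} and \eqref{eq:length} into Corollary~\ref{cor:weight}. The resulting exponent is
\[
   \frac{2\lambda\theta m}{3}-4\lambda A^2-4A\lambda^2m\geq\frac{\theta^2m}{36A}-A,
\]
which proves the theorem.\qed

\subsection{Weakly coupled blocks}

At scales where distant blocks interact only weakly, we will use the following estimate instead. The passage from the angle between two projections to such an inequality is as in \cite{FNW92}.

\begin{lemma}\label{lem:angle}
Let $B,B'\subseteq\Lambda$ be disjoint, and suppose that $J_{xy}\leq\bar J$ for all $x\in B$ and $y\in B'$. Set $\rho:=\bar J\,\av{M_B^2}_B^{1/2}\av{M_{B'}^2}_{B'}^{1/2}$. Then for every function $f$,
\[
   \av{Q_Bf\cdot Q_{B'}f}\geq-\rho\,\|Q_Bf\|\,\|Q_{B'}f\|.
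\]
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, it suffices to prove this conditionally on the spins outside $B\cup B'$, so we fix those spins. Let $h$ be a function of the spins in $B$, and put $\Lip(h):=\max_{x,\sigma}|\nabla_xh(\sigma)|$.

The function $E_Bh$ is the mean of $h$ under the Ising model on $B$ with an external field that is affine in $(\sigma_y)_{y\in B'}$. This makes sense for real values $\sigma_y\in[-1,1]$, and the derivative in $\sigma_y$ is $\Cov(h,\sum_{x\in B}J_{xy}\sigma_x)$. Both of the functions $\Lip(h)M_B\pm h$ are increasing, so FKG and (C4) give
\[
   \Big|\Cov\Big(h,\sum_{x\in B}J_{xy}\sigma_x\Big)\Big|\leq\Lip(h)\Cov\Big(M_B,\sum_{x\in B}J_{xy}\sigma_x\Big)\leq\bar J\av{M_B^2}_B\Lip(h).
\]
Thus $\Lip(E_Bh)\leq\bar J\av{M_B^2}_B\Lip(h)$. Repeating the argument for $B'$, we get $\Lip(E_{B'}E_Bh)\leq\rho^2\Lip(h)$. An eigenfunction of $E_{B'}E_B$ with eigenvalue in $(0,1)$ is a nonconstant function of the spins in $B$. Hence every such eigenvalue is at most $\rho^2$.

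By Jordan's lemma on pairs of projections, $L^2$ is an orthogonal sum of lines and planes that are invariant under $E_B$ and $E_{B'}$. On each line both projections act as $0$ or $1$, so the contribution to $\av{Q_Bf\cdot Q_{B'}f}$ is nonnegative. On each plane they project onto two lines at an angle $\phi\in(0,\pi/2)$. Then $\cos^2\phi$ is an eigenvalue of $E_{B'}E_B$, so $\cos\phi\leq\rho$. The operators $Q_B$ and $Q_{B'}$ project onto the perpendicular lines, which meet at the same angle. The claim thus holds on each summand, and Cauchy--Schwarz completes the proof.
\end{proof}

\section{The long-range Ising model}\label{sec:model}

We now work under the hypotheses of Theorem~\ref{thm:main}. For $\beta\leq\beta_c/2$ we have $\chi(L)\lesssim1$, and part (i) follows from \eqref{eq:classical}. So we assume that $\beta_c/2\leq\beta\leq\beta_c$. Then $J_{xy}\asymp|x-y|^{-d-\alpha}$ uniformly in $\beta$.

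Two quantities will be followed from scale to scale. Define
\[
   v(\ell):=\frac{\av{M_{\Lambda_\ell}^2}_{\Lambda_\ell}}{\ell^{d+\alpha}}=\frac{\chi(\ell)}{\ell^\alpha},
   \qquad\qquad
   g(\ell):=\frac{3\av{M_{\Lambda_\ell}^2}_{\Lambda_\ell}^2-\av{M_{\Lambda_\ell}^4}_{\Lambda_\ell}}{\ell^{2(d+\alpha)}}.
\]
The first measures the effect of the couplings of length about $\ell$. The second measures how far the block spin is from Gaussian. Note that $g(1)=2$.

\subsection{An averaged infrared bound}

For reflection positive couplings, the next lemma follows from the infrared bound. We give a direct proof for general $J$, by a block argument in the style of Dyson \cite{Dys69}. The analog for percolation is due to Hutchcroft \cite{Hut22}.

\begin{lemma}\label{lem:infrared}
For every finite $S\subseteq\Z^d$, every $x\in S$, and every $r\geq1$,
\[
   \sum_{y\in S\,:\,|y-x|\leq r}\av{\sigma_x\sigma_y}_S\lesssim r^\alpha .
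\]
In particular, $v(\ell)\lesssim1$.
\end{lemma}

\begin{proof}
By continuity in $\beta$ and the Griffiths inequality, it suffices to treat the state $\av{\cdot}=\av{\cdot}_{\Z^d}$ at $\beta<\beta_c$.

Let $B,B'$ be disjoint subsets of a cube of side $2\ell$. Choose $w\asymp\ell^{-d-\alpha}$ with $w\leq J_{xy}$ for all $x\in B$ and $y\in B'$. Subtracting $w$ from these couplings leaves a ferromagnet, whose partition function is no larger. Hence $\av{e^{-wM_BM_{B'}}}\leq1$ in every finite volume containing the cube, and so also in the limit. For real numbers $a,b$, we have
\[
   |a|+|b|-|a+b|\leq2\sqrt{\max(-ab,0)}\leq2w^{-1/2}e^{-wab/2}.
\]
It follows that $\av{|M_B|}+\av{|M_{B'}|}\leq\av{|M_{B\cup B'}|}+2w^{-1/2}$.

Set $a(\ell):=\ell^{-d}\av{|M_{\Lambda_\ell}|}$. Merging the $2^d$ subcubes of $\Lambda_{2\ell}$ one at a time gives
\[
   a(\ell)\leq a(2\ell)+C\ell^{(\alpha-d)/2}.
\]
Since $a(\ell)^2\leq\ell^{-d}\chi(\infty)\to0$ and $\alpha<d$, iteration yields $a(\ell)\lesssim\ell^{(\alpha-d)/2}$.

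For a positive sum $X$, H\"older's inequality and $\av{X^4}\leq3\av{X^2}^2$ imply that $\av{X^2}\leq3\av{|X|}^2$. Thus $\av{M_{\Lambda_\ell}^2}\lesssim\ell^{d+\alpha}$. For $\ell=3\lceil r\rceil$, the left side is at least $r^d\sum_{|y|\leq r}\av{\sigma_0\sigma_y}$.
\end{proof}

\subsection{Instability of Gaussian behavior}

The next lemma is a form of the renormalization group statement that the quartic coupling is relevant when $2\alpha>d$ \cite{FMN72}. It is important that the constant $c_0$ does not depend on $K$. Hutchcroft \cite{Hut25} similarly rules out mean-field behavior for long-range percolation by following moments as long edges are added.

\begin{lemma}\label{lem:growth}
There is a constant $c_0>0$, and for every even $K\geq2$ a constant $C_K$, such that for all $\ell\geq1$,
\begin{align}
   g(K\ell)&\geq K^{-d-2\alpha}g(\ell),\label{eq:crude}\\
   g(K\ell)+C_K\,g(K\ell)^{3/2}&\geq c_0\,K^{2\alpha-d}\,v(K\ell)^4\,g(\ell).\label{eq:growth}
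\end{align}
\end{lemma}

\begin{proof}
Divide $\Lambda_{K\ell}$ into $K^d$ cubes $B_i$ of side $\ell$, and put $Y_i:=\ell^{-(d+\alpha)/2}M_{B_i}$. Since $K$ is even, the cubes can be matched in adjacent pairs $\{i,i^*\}$. Fix $w\asymp1$ such that $w\ell^{-d-\alpha}\leq J_{xy}$ whenever $0<|x-y|\leq2\ell$. For $t\in[0,1]$, let $\av{\cdot}_t$ be the measure $\mu_{\Lambda_{K\ell}}$ tilted by
\[
   \exp\Big(-(1-t)\frac w2\sum_iY_iY_{i^*}\Big),
\]
and write $q_t$ and $\kappa_t$ for its cumulants. This is a ferromagnet. Its couplings increase with $t$, and those inside each cube are unchanged. Comparing it with independent cubes by means of (C2), we see that
\begin{equation}\label{eq:independent}
   q_t\Big(\sum_ia_iY_i\Big)\geq g(\ell)\sum_ia_i^4\qquad\text{whenever all }a_i\geq0.
\end{equation}
The sum $X_1:=\sum_iY_i$ satisfies
\begin{equation}\label{eq:top}
   \av{X_1^2}_1=K^{d+\alpha}v(K\ell),\qquad q_1(X_1)=K^{2d+2\alpha}g(K\ell).
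\end{equation}
Together with \eqref{eq:independent}, this proves \eqref{eq:crude}.

To prove \eqref{eq:growth}, define $X_t:=\sum_ia_i(t)Y_i$ by solving the linear system
\[
   a_i'(t)=-w\av{X_tY_{i^*}}_t,\qquad a_i(1)=1,
\]
backward in time. Lemma~\ref{lem:infrared} gives $0\leq\av{Y_iY_j}_t\lesssim1$, so each $a_i(t)$ lies between $1$ and a constant depending on $K$. The system is chosen to cancel the product terms in \eqref{eq:d2} and \eqref{eq:d4}. What remains is
\begin{align}
   \frac{d}{dt}\av{X_tY_j}_t&=-\frac w2\sum_iq_t(X_t,Y_j,Y_i,Y_{i^*})\leq0,\label{eq:flow2}\\
   \frac{d}{dt}\,q_t(X_t)&=-\frac w2\sum_i\kappa_t(X_t,X_t,X_t,X_t,Y_i,Y_{i^*}).\label{eq:flow4}
\end{align}

All sixth cumulants of the $Y_i$ are nonnegative by (C2). So the sum in \eqref{eq:flow4} is at most $\max_ia_i(t)^4$ times the sixth cumulant of $X_1$ under $\av{\cdot}_t$. By (C3) and (C2), that cumulant is at most $6q_t(X_1)^{3/2}\leq6q_1(X_1)^{3/2}$. Integrating \eqref{eq:flow4}, we obtain a constant $C_K'$ with
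\begin{equation}\label{eq:conserved}
   q_0(X_0)\leq q_1(X_1)+C_K'\,q_1(X_1)^{3/2}.
\end{equation}

On the other hand, \eqref{eq:flow2} shows that
\[
   a_i(0)=1+w\int_0^1\av{X_tY_{i^*}}_t\,dt\geq w\av{X_1Y_{i^*}}_1,
\]
and hence $\sum_ia_i(0)\geq w\av{X_1^2}_1$. Now \eqref{eq:independent}, convexity, and \eqref{eq:top} give
\[
   q_0(X_0)\geq g(\ell)\,K^{-3d}\Big(\sum_ia_i(0)\Big)^4\geq w^4K^{d+4\alpha}v(K\ell)^4g(\ell).
\]
Inserting this in \eqref{eq:conserved} and dividing by $K^{2d+2\alpha}$ proves \eqref{eq:growth} with $c_0=w^4$.
\end{proof}

The quantity $g(\ell)$ refers to an isolated cube. We next transfer it to blocks inside a much larger box, in the form required by Assumption~\ref{ass:blocks}(3). For $\ell\leq L$, fix a partition $\cP(\ell)$ of $\Lambda_L$ into rectangular boxes whose sides all have length in $[\ell,2\ell)$.

\begin{lemma}\label{lem:transfer}
For every $g_*>0$ there are $N\geq1$ and $\theta\in(0,1]$ with the following property. If $g(\ell)\geq g_*$ and $L\geq N\ell$, then under $\mu_{\Lambda_L}$,
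\[
   \sum_{B\in\cP(\ell)}q(M_B,M_B,M_B,M)\geq\theta\,\ell^{d+\alpha}\av{M^2}.
\]
\end{lemma}

\begin{proof}
We first claim that for positive sums $Y,Y'$ in any ferromagnet,
\begin{equation}\label{eq:six}
   \kappa(Y,Y,Y,Y,Y',M)\leq36\av{Y^2}\av{YY'}\av{YM}.
\end{equation}
By \eqref{eq:product}, the left side equals
\[
   \kappa(Y,Y,Y,Y,Y'M)+4\,q(Y,Y,Y,Y')\av{YM}+4\av{YY'}\,q(Y,Y,Y,M).
\]
Each of these three terms is at most $12\av{Y^2}\av{YY'}\av{YM}$. For the last two, this holds because $q(Y,Y,Y,X)\leq3\av{Y^2}\av{YX}$ for any positive sum $X$. The first equals $\Cov(Y^4,Y'M)-6\av{Y^2}\Cov(Y^2,Y'M)$, which is at most $\Cov(Y^4,Y'M)$. Two applications of (C1) give
\[
   \Cov(Y^4,Y'M)\leq4\av{YM}\av{Y^3Y'}\leq12\av{Y^2}\av{YY'}\av{YM},
\]
and \eqref{eq:six} follows.

For $B\in\cP(\ell)$, put $Y_B:=\ell^{-(d+\alpha)/2}M_B$, and define
\[
   m_B:=\av{Y_BM},\qquad q_B:=q(Y_B,Y_B,Y_B,M).
\]
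Our goal is to show that $\sum_Bq_B\geq\theta\sum_Bm_B$. Write $B\sim B'$ if $B$ and $B'$ are distinct blocks at distance at most $N\ell$. If $N$ is large and $L\geq N\ell$, then for each $B$ the number of blocks $B'\sim B$ is comparable to $N^d$. Lemma~\ref{lem:infrared} gives
\begin{equation}\label{eq:neighbors}
   \av{Y_B^2}\lesssim1,\qquad\sum_{B'\sim B}\av{Y_BY_{B'}}\lesssim N^\alpha .
\end{equation}

Choose $w\asymp N^{-d-\alpha}$ such that $w\ell^{-d-\alpha}\leq J_{xy}$ whenever $x\in B$, $y\in B'$, and $B\sim B'$. Fix such a pair of blocks. For $t\in[0,1]$, let $\av{\cdot}_t$ be the ferromagnet obtained by tilting $\mu_{\Lambda_L}$ by $\exp(-(1-t)wY_BY_{B'})$. Then $q_t(Y_B)\geq g_*$ by (C2), because $B$ contains a cube of side $\ell$. From \eqref{eq:d2} and \eqref{eq:neighbors}, we also have
\[
   \av{Y_{B'}M}_t\geq m_{B'}-Cw(m_B+m_{B'}).
\]
In \eqref{eq:d4}, keep just one of the nonnegative product terms, and bound the sixth cumulant by \eqref{eq:six}. This gives
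\[
   \frac{d}{dt}\,q_t(Y_B,Y_B,Y_B,M)\geq w\Big(g_*\av{Y_{B'}M}_t-C\av{Y_BY_{B'}}\,m_B\Big).
\]
The value at $t=0$ is nonnegative, so integration yields
\[
   q_B\geq w\Big(g_*m_{B'}-Cg_*w(m_B+m_{B'})-C\av{Y_BY_{B'}}\,m_B\Big).
\]
Summing over ordered pairs $B\sim B'$ and using \eqref{eq:neighbors}, we arrive at
\[
   CN^d\sum_Bq_B\geq w\big(cg_*N^d-Cg_*wN^d-CN^\alpha\big)\sum_Bm_B.
\]
Since $\alpha<d$, the expression in parentheses is positive once $N$ is large enough in terms of $g_*$.
\end{proof}

\begin{corollary}\label{cor:many}
For every $g_*>0$ there is $c_*>0$ such that the following holds. If $g(\ell)\geq g_*$ for at least $m$ powers of two $\ell\leq L$, then $\trel(L)\geq c_*e^{c_*m}\chi(L)$.
\end{corollary}

\begin{proof}
Take $N$ and $\theta$ from Lemma~\ref{lem:transfer}, and discard the at most $1+\log_2N$ scales that exceed $L/N$. If none remain, use \eqref{eq:classical}. Otherwise, call the remaining scales $\ell_1<\ell_2<\cdots$, and set $\cP_k:=\cP(\ell_k)$ and $s_k:=\ell_k^{(d+\alpha)/2}$. We check Assumption~\ref{ass:blocks} with $A\lesssim1$.

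If $y$ and $z$ share a block of $\cP_k$, then $\ell_k\geq|y-z|/2$. So condition (1) follows by summing geometric series. For $j\leq k$, Lemma~\ref{lem:infrared} gives
\[
   \av{Y_{j,x}Y_{k,x}}\lesssim\frac{\ell_j^d\,\ell_k^\alpha}{s_js_k}=\Big(\frac{\ell_j}{\ell_k}\Big)^{(d-\alpha)/2},
\]
which implies condition (2). Condition (3) is Lemma~\ref{lem:transfer}. Now apply Theorem~\ref{thm:criterion}.
\end{proof}

\subsection{Block dynamics}

Inequality \eqref{eq:growth} says little at scales where $v$ is small. There we compare dynamics that resample whole blocks. Under $\mu_{\Lambda_L}$, define
\[
   H_\ell:=\ell^{-d}\sum_{x\in\Z^d}Q_{(x+\Lambda_\ell)\cap\Lambda_L},
\]
and let $T_\ell$ be its inverse spectral gap. Thus $T_1=\trel(L)$.

If $\ell\leq L$, then at most $(2L)^d$ of these blocks $B$ are nonempty, and each satisfies $\|Q_BM\|^2\leq\ell^d\chi(\ell)$ by (C4). Testing with $M$ therefore gives
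\begin{equation}\label{eq:block-lower}
   T_\ell\geq2^{-d}\chi(L)/\chi(\ell),\qquad\ell\leq L.
\end{equation}

The next lemma uses a slowly varying cutoff, as do the inverse-square gap criteria for frustration-free Hamiltonians \cite{GM16,Ans20}.

\begin{lemma}\label{lem:blocks}
There is a constant $C_0\geq1$ such that for all integers $\ell\geq1$ and $K\geq2$,
\[
   T_{K\ell}\leq C_0+C_0\big(K^{-2}+v(\ell)K^{-\alpha}\big)T_\ell .
\]
\end{lemma}

\begin{proof}
Put $R:=K\ell$. Let $h$ be an eigenfunction of $H_R$ with eigenvalue $1/T_R$ and $\|h\|=1$. Define $f:=H_\ell^{-1}h$ and $f_x:=Q_{(x+\Lambda_\ell)\cap\Lambda_L}f$. Then
\begin{equation}\label{eq:pieces}
   \ell^{-d}\sum_xf_x=h,\qquad\ell^{-d}\sum_x\|f_x\|^2=\av{h\,H_\ell^{-1}h}\leq T_\ell .
\end{equation}

Choose a tent function $\varphi\geq0$ on $\Z^d$ that is supported in $\{0,\ldots,R-\ell\}^d$, has $\sum_x\varphi(x)=R^d$, and has Lipschitz constant $O(1/R)$. Set $h_y:=\ell^{-d}\sum_x\varphi(x-y)f_x$. Then $h=R^{-d}\sum_yh_y$. Moreover, $h_y$ lies in the range of $Q_{(y+\Lambda_R)\cap\Lambda_L}$, because $x+\Lambda_\ell\subseteq y+\Lambda_R$ whenever $\varphi(x-y)\neq0$. By Cauchy--Schwarz,
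\[
   1=\Big(R^{-d}\sum_y\av{h\,h_y}\Big)^2\leq\av{h\,H_Rh}\cdot R^{-d}\sum_y\|h_y\|^2 .
\]
Writing $\Phi(z):=R^{-d}\sum_y\varphi(y)\varphi(y+z)$ and using \eqref{eq:pieces}, we deduce that
\begin{equation}\label{eq:localize}
   T_R\leq\ell^{-2d}\sum_{x,x'}\Phi(x-x')\av{f_xf_{x'}}
   =\Phi(0)-\ell^{-2d}\sum_{x,x'}\big(\Phi(0)-\Phi(x-x')\big)\av{f_xf_{x'}}.
\end{equation}
Here $\Phi(0)\lesssim1$, and
\[
   0\leq\Phi(0)-\Phi(z)=\frac{1}{2R^d}\sum_y\big(\varphi(y+z)-\varphi(y)\big)^2\lesssim\min\big(1,|z|^2/R^2\big).
\]

Define $\rho(z):=1$ for $|z|\leq2\ell$, and $\rho(z):=Cv(\ell)\,(\ell/|z|)^{d+\alpha}$ otherwise. Then $\av{f_xf_{x'}}\geq-\rho(x-x')\|f_x\|\|f_{x'}\|$, by Cauchy--Schwarz in the first case and by Lemma~\ref{lem:angle} in the second. So \eqref{eq:pieces} and \eqref{eq:localize} give
\[
   T_R\lesssim1+T_\ell\,\ell^{-d}\sum_z\min\big(1,|z|^2/R^2\big)\rho(z)\lesssim1+\big(K^{-2}+v(\ell)K^{-\alpha}\big)T_\ell,
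\]
where the last step uses $\alpha<2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(i)}

We first fix the constants. Let $\delta:=1/(8C_0)$, and choose an integer $b\geq1$ with $2^{-(2-\alpha)b}\leq\delta$. Since $2\alpha>d$, we can choose $K=2^p\geq2$ with $c_0K^{2\alpha-d}\delta^4\geq4$. Set
\[
   g_*:=\min(1,C_K^{-2}),\qquad D:=(d+2\alpha)p,\qquad\eta:=\frac{1}{2p(D+1)}.
\]

Let $n$ be the largest integer with $2^{\alpha n}\leq c_1\chi(L)$, where $c_1$ is a small constant. We may assume that $n\geq1$, since otherwise $\chi(L)\lesssim1$ and \eqref{eq:classical} suffices. If $c_1$ is small enough, then the bound $\chi(\ell)\lesssim\ell^\alpha$ and \eqref{eq:block-lower} ensure that
\begin{equation}\label{eq:range}
   2^n\leq L,\qquad\text{and}\qquad T_{2^k}\geq2C_0\quad\text{for }0\leq k\leq n.
\end{equation}
As $2^{\alpha n}\asymp\chi(L)$, it is enough to prove that $\trel(L)\gtrsim e^{cn}\chi(L)$. Call $k\in\{1,\ldots,n\}$ {\em weak} if $v(2^k)\leq\delta$.

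\paragraph{Case 1: At least $\eta n$ indices are weak}
Put $\tau_k:=2^{\alpha k}T_{2^k}$. By \eqref{eq:range}, the additive constant in Lemma~\ref{lem:blocks} can be absorbed into the left side. This gives
\[
   \tau_k\leq2C_0\big(2^{-(2-\alpha)(k-j)}+v(2^j)\big)\tau_j,\qquad0\leq j<k\leq n.
\]
Hence $\tau_j\gtrsim\tau_k$ whenever $j\leq k$, and $\tau_j\geq2\tau_k$ if $j$ is weak and $k\geq j+b$. Select weak indices $k_1<\cdots<k_m$ whose gaps are at least $b$, with $m\geq\eta n/b$. Then
\[
   \trel(L)=\tau_0\gtrsim\tau_{k_1}\geq2^{m-1}\tau_{k_m}\gtrsim2^m\tau_n\gtrsim2^{\eta n/b}\chi(L).
\]

\paragraph{Case 2: Fewer than $\eta n$ indices are weak}
For $0\leq j\leq n/p$, define
\[
   y_j:=\max\big(0,\log_2(g_*/g(K^j))\big).
\]
Then $y_0=0$, and $y_j\leq y_{j-1}+D$ by \eqref{eq:crude}.

Suppose that $y_j>0$ and that $pj$ is not weak. Then $C_Kg(K^j)^{1/2}\leq1$, so \eqref{eq:growth} gives $2g(K^j)\geq4g(K^{j-1})$. In this case, $y_j\leq y_{j-1}-1$. It follows that the sequence can increase only when $pj$ is weak, and its total increase is at most $D\eta n$. Since it stays nonnegative, it drops by one or more at most $D\eta n$ times.

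Thus $y_j>0$ for at most $(D+1)\eta n=n/(2p)$ values of $j$. This leaves at least $n/(2p)-1$ scales $K^j\leq L$ with $g(K^j)\geq g_*$, and Corollary~\ref{cor:many} finishes the proof.\qed

\subsection{The critical point}

Part (i) of Theorem~\ref{thm:main} implies part (ii) unless $\chi(L)$ is smaller than $L^\alpha$ by a power. In that case the longest couplings are negligible. We can then play the Simon--Lieb inequality against a diffusive bound on the spread of correlations, as is done for the nearest-neighbor model in \cite{MSW25}.

\begin{lemma}\label{lem:short}
Let $\beta=\beta_c$, fix $\zeta\in(0,1)$, and put $r:=L^{1-\zeta/(2d+2\alpha)}$. If $L$ is sufficiently large and $\chi(L)\leq L^{\alpha-\zeta}$, then
\[
   \trel(L)\gtrsim\frac{L^2\,r^{\alpha-2}}{(\log L)^5}.
\]
Here and in the proof, the constants may depend on $\zeta$.
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda_L$, and call a pair $\{x,y\}\subseteq\Lambda$ {\em long} if $|x-y|>r$. Let $\mu'$ be the ferromagnet on $\Lambda$ in which the long couplings are deleted. Denote its expectation by $\av{\cdot}'$ and its generator by $-H'$.

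\paragraph{Step 1: A distant correlation}
By averaging, there is a site $o$ at distance at least $L/4$ from $\Z^d\setminus\Lambda$ with $\av{\sigma_oM}\lesssim\chi(L)$. For $x\in\Lambda$, let $D_x$ be the sum of $J_{xy}$ over those $y\in\Z^d$ for which $y\notin\Lambda$ or $|x-y|>r$. We claim that
\begin{equation}\label{eq:critical}
   \sum_{x\in\Lambda}\av{\sigma_o\sigma_x}'D_x\gtrsim1.
\end{equation}

To prove this, keep $o$ fixed and consider the model on a finite set $\Omega\supseteq\Lambda$ at $\beta<\beta_c$. Replace each long pair $\{x,y\}$ by a new spin $\sigma_a$, coupled to both $x$ and $y$ with strength $\tilde J$, where $\cosh(2\tilde J)=e^{2J_{xy}}$. This preserves the law of the original spins. We have $\tilde J^2\lesssim J_{xy}$, and for $z\in\Omega$,
\[
   \av{\sigma_a\sigma_z}=\tfrac12\tanh(2\tilde J)\av{(\sigma_x+\sigma_y)\sigma_z}_\Omega\leq\tilde J\av{(\sigma_x+\sigma_y)\sigma_z}_\Omega .
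\]
The enlarged graph induces the model $\mu'$ on $\Lambda$. Applying (C5) with $S=\Lambda$ and summing over $z\in\Omega\setminus\Lambda$ gives
\[
   \sum_{z\in\Omega}\av{\sigma_o\sigma_z}_\Omega\leq L^d+C\chi(\infty)\sum_{x\in\Lambda}\av{\sigma_o\sigma_x}'D_x .
\]
Let $\Omega\uparrow\Z^d$, divide by $\chi(\infty)$, and let $\beta\uparrow\beta_c$. This proves \eqref{eq:critical}.

The sites with $|x-o|<L/8$ have $D_x\lesssim r^{-\alpha}$, so they contribute at most $C\chi(L)r^{-\alpha}\leq CL^{-\zeta/2}$ to \eqref{eq:critical}. Since $D_x\lesssim1$ everywhere, there is a site $x\in\Lambda$ with
\begin{equation}\label{eq:far}
   |x-o|\geq L/8,\qquad\av{\sigma_o\sigma_x}'\gtrsim L^{-d}.
\end{equation}

\paragraph{Step 2: A slow function for $\mu'$}
We use exponential weights in the manner of Davies \cite{Dav92}. In this step, all norms and projections refer to $\mu'$. Define
\[
   f_t:=e^{-tH'}\sigma_o,\qquad\xi:=\frac{(\log L)^2}{L},\qquad\varphi_y:=e^{\xi|y-o|},\qquad\mathcal{E}(t):=\sum_y\varphi_y^2\,\|Q_yf_t\|^2 .
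\]
Then $\mathcal{E}(0)\leq1$, and
\begin{align*}
   \frac{d}{dt}\mathcal{E}(t)&=-\sum_{y,z}(\varphi_y^2+\varphi_z^2)\av{Q_yf_t\cdot Q_zf_t}'\\
   &=-2\Big\|\sum_y\varphi_yQ_yf_t\Big\|^2-\sum_{y,z}(\varphi_y-\varphi_z)^2\av{Q_yf_t\cdot Q_zf_t}'.
\end{align*}
Apply Lemma~\ref{lem:angle} to $\{y\}$ and $\{z\}$, with $\rho=0$ for long pairs and $\rho=J_{yz}$ for the others. For the latter pairs, $(\varphi_y-\varphi_z)^2\lesssim\xi^2|y-z|^2\varphi_y\varphi_z$ because $\xi r\leq1$. Therefore
\[
   \frac{d}{dt}\mathcal{E}(t)\leq C\xi^2r^{2-\alpha}\mathcal{E}(t).
\]
It follows that $\mathcal{E}(t)\lesssim1$ for $t\leq t_*:=\xi^{-2}r^{\alpha-2}$. Note that $t_*\leq L^2$.

Let $x$ be the site in \eqref{eq:far}. For $t\leq t_*$, we have
\[
   \Big|\frac{d}{dt}\av{f_t\,\sigma_x}'\Big|=|\av{Q_xf_t\cdot\sigma_x}'|\leq\|Q_xf_t\|\lesssim e^{-(\log L)^2/8}.
\]
Hence $\|f_t\|\geq\av{f_t\,\sigma_x}'\gtrsim L^{-d}$ on $[0,t_*]$. The derivative of $-\log\|f_t\|$ is the Rayleigh quotient of $f_t$. So for some $t\leq t_*$, the function $f:=f_t$ satisfies
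\begin{equation}\label{eq:slow}
   \av{f^2}'\gtrsim L^{-2d},\qquad\av{f\,H'f}'\lesssim\frac{\log L}{t_*}\av{f^2}'.
\end{equation}
Moreover, $|f|\leq1$, and $f$ is odd under the global spin flip.

\paragraph{Step 3: Restoring the long couplings}
Let $W:=\sum J_{yz}\sigma_y\sigma_z$, where the sum is over long pairs. Then $\mu_\Lambda\propto e^W\mu'$. For any integer $k\geq1$, the Griffiths inequalities and (C1) show that
\[
   \av{W^{2k}}'\leq\av{W^{2k}}\leq(Cr^{-d-\alpha})^{2k}\av{M^{4k}}\leq C(k)\big(r^{-d-\alpha}L^d\chi(L)\big)^{2k}\leq C(k)\,L^{-\zeta k}.
\]
Taking $k$ large, we see that the event $\{|W|>1\}$ has probability $O(L^{-4d-2})$ under both measures. In particular, its complement has probability at least $1/2$ under both, and so $d\mu_\Lambda/d\mu'\asymp1$ on that complement. For any function $0\leq F\leq1$, we thus have
\[
   \av{F}\lesssim\av{F}'+L^{-4d-2},\qquad\av{F}'\lesssim\av{F}+L^{-4d-2}.
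\]

Apply this to $f^2$ and to each $(\nabla_yf)^2$. The local fields are bounded, so $c_y\asymp1$ in \eqref{eq:dirichlet} for both models. Using \eqref{eq:slow}, we get $\av{f^2}\gtrsim\av{f^2}'$ and
\[
   \av{f\,Hf}\lesssim\av{f\,H'f}'+L^{-3d-2}\lesssim\frac{\log L}{t_*}\av{f^2}.
\]
Since $f$ is odd, $\av{f}=0$, and we conclude that $\trel(L)\gtrsim t_*/\log L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $\eps_1$ be the exponent obtained in part (i), and choose $\zeta\in(0,1)$ with $(\alpha-\zeta)(1+\eps_1)>\alpha$. If $\chi(L)>L^{\alpha-\zeta}$, then part (i) gives $\trel(L)\gtrsim L^{(\alpha-\zeta)(1+\eps_1)}$. Otherwise, for large $L$, Lemma~\ref{lem:short} gives
\[
   \trel(L)\gtrsim L^{\alpha+(2-\alpha)\zeta/(2d+2\alpha)}(\log L)^{-5}.
\]
Both exponents exceed $\alpha$. The finitely many remaining values of $L$ are covered by decreasing $c$. Finally, part (i) remains true when $\eps$ is decreased, because $\chi(L)\geq1$.
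\end{proof}

\end{document}
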